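\documentclass[12pt]{amsart}

\numberwithin{equation}{section}
\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{dsfont}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand\bv{{\mathbf v}}
\newcommand\bE{{\mathbb E}}
\newcommand\bN{{\mathbb N}}
\newcommand\bP{{\mathbb P}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cA{{\mathcal A}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cK{{\mathcal K}}
\newcommand\cO{{\mathcal O}}
\newcommand\Id{{\mathds{1}}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\Var{\operatorname{Var}}
\newcommand\ve{\varepsilon}

\title[Random walk in mixing environment]{Non-perturbative invariance principle for random walk in a mixing dynamical environment}
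\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove the invariance principle, in every dimension, for an elliptic random walk in a dynamical environment whose correlations decay in time like $e^{-\gamma t^\theta}$ with $\theta>1/2$. Neither smallness nor uniform mixing is required, so Markov environments with a spectral gap are covered. Any polynomial decay of correlations in space makes the result quenched. For $\theta<1/3$ the CLT can fail.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}
A random walk in an evolving environment is expected to be diffusive whenever the environment forgets its past quickly. Dolgopyat and Liverani \cite{DL} proved this, with no smallness assumption, when the sites carry independent finite state Markov chains, and they pointed to weaker mixing as the remaining problem.

The general CLTs available so far need one of three additional ingredients. The first is a weak dependence of the walk on the environment (\cite{BZ, DKL, BK} and, for environments with a spectral gap, \cite{ABF}). The second is mixing which is uniform over the past of the environment, or over the part of it that a path can observe (\cite{RV, BV1, BV2}). The third is an exact regeneration structure, built model by model (\cite{MV, ABBT}). Assuming only decay of covariances, the law of large numbers is known for $d=1$ (\cite{BHT, Al}), and the behavior of the fluctuations is raised as an open question in \cite{BHT, BHKT}. Here we prove the CLT from decay of covariances and ellipticity alone, and we show that a superpolynomial rate of decay is not enough.

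Let $\Lambda\subset\bZ^d$ be finite. An environment is a random field $\omega=(\omega_{t,x})_{(t,x)\in\bZ\times\bZ^d}$ of probability distributions on $\Lambda$, whose law is invariant under the space-time shifts $\tau_{t,x}$. Given $\omega$, the walk starts at $X_0=0$ and jumps from $x$ to $x+z$ at time $t$ with probability $\omega_{t,x}(z)$. We write $P^\omega, E^\omega$ for its quenched law and expectation, and $\bP,\bE$ for the joint (annealed) ones. In the following conditions $C,\alpha,\alpha',\gamma,\kappa$ are positive constants and $f,f'$ are arbitrary measurable functions bounded by $1$.

\begin{itemize}
\item[(T$_\theta$)] If $f,f'$ depend only on the restriction of $\omega$ to a space-time cube of side $L\geq1$, $f$ through times $\leq s$ and $f'$ through times $\geq s+t$, where $t\geq 1$, then
\[
|\Cov(f,f')|\leq CL^\alpha e^{-\gamma t^\theta}.
\]
\item[(S)] If $f$ depends only on the restriction of $\omega$ to a space-time cube of side $L\geq 1$, then for all $x\neq0$
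\[
|\Cov(f,f\circ\tau_{0,x})|\leq CL^\alpha|x|^{-\alpha'}.
\]
\item[(E)] There are a set $\Lambda_0\subset\Lambda$, such that $\Lambda_0-\Lambda_0$ and $\Lambda-\Lambda$ generate the same group, and distinct $z_1,z_2\in\Lambda_0$ with the following property. If $\cG=\sigma(\omega_{t,x}:(t,x)\neq(0,0))$, then almost surely
\[
\min_{z\in\Lambda_0}\bE(\omega_{0,0}(z)\,|\,\cG)\geq\kappa,\qquad
\bE(\omega_{0,0}(z_1)\omega_{0,0}(z_2)\,|\,\cG)\geq\kappa .
\]
\end{itemize}
Condition (E) holds for uniformly elliptic walks, but it also allows the transition probabilities to vanish.

\begin{theorem}
\label{th-main}
Let $d\geq1$. Assume {\rm(E)}, and {\rm(T$_\theta$)} for some $\theta>1/2$.
\begin{enumerate}[(a)]
\item There are $\bv\in\bR^d$ and a matrix $\Sigma\geq 0$ such that $X_n/n\to\bv$ almost surely and, under $\bP$, the process
\begin{equation}\label{eq:rescaled}
\left(\frac{X_{\lfloor nt\rfloor}-nt\bv}{\sqrt n}\right)_{t\in[0,1]}
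\end{equation}
converges weakly to the Brownian motion with covariance $\Sigma$.
\item The range of $\Sigma$ is the linear span of $\Lambda-\Lambda$. Thus $\Sigma>0$ unless $\Lambda$ lies in a proper affine subspace.
\item If {\rm(S)} also holds, then for almost every $\omega$ the process \eqref{eq:rescaled} converges under $P^\omega$ to the same limit.
\end{enumerate}
\end{theorem}

Some spatial assumption is needed in (c), as one sees from environments which are constant in space and i.i.d.\ in time. The restriction on $\theta$ cannot be removed either.

\begin{theorem}
\label{th-counter}
For each $0<\theta<1/3$ and $\delta>0$ there is a uniformly elliptic environment on $\bZ^2$ satisfying {\rm(T$_\theta$)} for which $(X_n-a_n)/n^{1-\delta}$ is not tight under $\bP$, for any choice of $a_n\in\bR^2$.
\end{theorem}

\begin{rem}
Theorem \ref{th-main} contains the result of \cite{DL}. There $\omega_{t,u}=q_{x^t_u}$, where the $(x^t_u)_t$ are independent stationary finite Markov chains with transition matrix $p_{ab}>0$. Conditions {\rm(T$_1$)} and {\rm(S)} are clear. Given all the other variables, $x^0_0$ takes each value with probability at least $\min p_{ab}^2$. So {\rm(E)} holds with $\Lambda_0=\Lambda=\bigcup_a\operatorname{supp}q_a$, unless every $q_a$ is a point mass. In that case the walk is deterministic given $\omega$, so it has no nondegenerate quenched limit, but (a) and (b) still follow from Theorem \ref{th-main}.\footnote{Assume $|\Lambda|\geq2$, the other case being trivial. Let $\Pi$ be the matrix whose rows all equal the stationary distribution. For small $\ve$ the stochastic matrices $p'=(1-\ve)I+\ve\Pi$ and $p''=(p-\ve\Pi)/(1-\ve)$ are positive, and $p=p'p''$. Use this to insert a state $y^t_u$ between $x^t_u$ and $x^{t+1}_u$. Given all the $y$'s, the $x^t_u$ are independent. Hence $\bar\omega_{t,u}=\bE(q_{x^t_u}|y^{t-1}_u,y^t_u)$ gives the walk the same annealed law, and $\bar\omega$ is uniformly elliptic and satisfies (T$_1$).}
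\end{rem}

\begin{rem}
Let $\omega_{t,x}=\Phi(\eta_t(x+\cdot))$, where $\Phi$ is uniformly elliptic and $\eta$ is a stationary, translation invariant Markov process whose semigroup converges to equilibrium exponentially fast in $L^2$. Then {\rm(T$_1$)} holds, and so do (a) and (b). If $\Phi$ is local and $\eta$ is a spin system with bounded finite range rates and a product invariant measure, then {\rm(S)} follows from the finite speed of propagation. This covers the East and FA-1f models at all densities (see \cite{CMRT} for their gap). For local $\Phi$, {\rm(T$_1$)} and {\rm(S)} also hold for the supercritical contact process in its upper invariant measure, in any dimension. Indeed, by duality and \cite[Theorem I.2.30]{Li}, $\eta_t(x)$ is determined by the graphical construction within distance $r$ of $(t,x)$, except with probability $Ce^{-cr}$.
\end{rem}

\begin{rem}
We do not know what happens for $1/3\leq\theta\leq1/2$. The example of Theorem \ref{th-counter} violates {\rm(S)}, so slower decay in time may suffice for environments which also mix in space. Theorem \ref{th-main} does not contain the results of \cite{RV, BV2, ABBT}, which allow polynomial rates under their stronger structural hypotheses. We treat only walks in discrete time.
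\end{rem}

The heart of the proof is Proposition \ref{pr-merge}: after $n$ steps, the quenched laws of two walks started at neighboring sites are at distance $n^{-1/2+o(1)}$. We obtain it from entropy increments, as in \cite{KV, BDKY}. That method controls the environment seen from the particle, about which we know nothing a priori. To pass to the original measure we force the walk to reach a prescribed point, an idea from \cite{CZ}. Forcing every step would be too expensive, and would lead back to a smallness condition. Section \ref{sec:steer} shows that only $\ell^{1/2+\ve}$ steps out of $\ell$ need be forced. This is where the exponent $1/2$ comes from.

\section{Decoupling}
\label{sec:prelim}
This section fixes the conventions and collects the tools used in Sections \ref{sec:steer}--\ref{sec:proof}.

Pick $z_0\in\Lambda_0$. The walk $X_t-tz_0$ lives on the lattice generated by $\Lambda-\Lambda$, and its environment inherits each of (T$_\theta$), (S), (E), with different constants. Identifying this lattice with $\bZ^{d'}$ and renaming $d'$, we may assume that {\em $0\in\Lambda_0$ and $\Lambda_0$ generates $\bZ^d$}. Part (b) then says that $\Sigma>0$.

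Let $R=\max_\Lambda|z|$, and let $\bar z$ be the barycenter of $\Lambda_0$. Every $x\in\bZ^d$ can be written as $\sum_{z\in\Lambda_0}n_zz$ with integers $|n_z|\leq C|x|$ of zero sum. Hence there is $C_0\geq1$ such that
\begin{equation}\label{eq:reach}
\begin{gathered}
G\bar z+x\text{ is a sum of $G$ elements of }\Lambda_0\\
\text{whenever $G\geq C_0|x|$ is a multiple of }|\Lambda_0|.
\end{gathered}
\end{equation}

Attach to each site $(t,x)$ two {\em arrows} with law $\omega_{t,x}$ and a spare uniform variable, all independent given $\omega$. We call $\omega$, together with these variables, {\em the field}. It satisfies (T$_\theta$), because functions of disjoint sets of sites are independent given $\omega$. The walk $X$ is the path from $(0,0)$ which follows the first arrows. The second arrows are used only in Section \ref{sec:proof}. We write $P_{s,t}(x,y)$ for the quenched probability to go from $(s,x)$ to $(t,y)$.

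Fix $\beta\in(1,2)$ with $\beta\theta>1$. Given a large parameter $n$, set
\[
g=\lceil(\log n)^\beta\rceil .
\]
A quantity is {\em polynomial} if it is $\cO(n^C)$ for some $C$, and {\em negligible} if it is $\cO(n^{-C})$ for every $C$. An event holds {\em with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $Y\prec y$, or $Y=\cO_\prec(y)$, if for each $\ve>0$ we have $|Y|\leq n^\ve y$ w.o.p. Such bounds are always uniform in the other parameters, so they hold simultaneously for polynomially many variables. All our variables are polynomially bounded. Hence a bound $Y\prec y$, with $y$ deterministic and $1/y$ polynomial, passes to moments and to conditional expectations.

Let $\cF_s$ be generated by the field at the sites with $0\leq t<s$ and $|x|\leq n^p$. The constant $p$ is taken so large that all the sites which occur below satisfy $t,|x|\leq n^p$.

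\begin{lemma}\label{lm-dec}
Let $(f_i)$ be polynomially many, polynomially bounded functions of the field at the sites with $s+g\leq t\leq n^p$ and $|x|\leq n^p$. Let $\bar f_i=\bE f_i$. If $\iota$ is an $\cF_s$ measurable index, then $\bE|\bE(f_\iota|\cF_s)-\bar f_\iota|$ is negligible.
\end{lemma}
\begin{proof}
If $\sigma_i$ is the sign of $\bE(f_i|\cF_s)-\bar f_i$, then by (T$_\theta$)
\[
\bE|\bE(f_i|\cF_s)-\bar f_i|=\Cov(\sigma_i,f_i)\leq Cn^Ce^{-\gamma g^\theta}.
\]
This is negligible since $\beta\theta>1$. Now sum over $i$.
\end{proof}

We use John's theorem \cite{Jo}: each convex body in $\bR^d$ lies between $c+\cE$ and $c+d\cE$, for a point $c$ and an ellipsoid $\cE$ centered at $0$. For a body symmetric about $0$ one can take $c=0$.

\begin{lemma}\label{lm-azuma}
Let $\|\cdot\|$ be a norm on $\bR^d$, possibly depending on $n$, with $\|\cdot\|\leq C|\cdot|$. Let $\eta_1,\dots,\eta_J$ be polynomially many, polynomially bounded vectors, adapted to a filtration $(\cG_j)$. If $\|\eta_j\|\prec\rho$ with $\rho\geq1$, then
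\[
\Big\|\sum_{j\leq J}\big(\eta_j-\bE(\eta_j|\cG_{j-1})\big)\Big\|\prec\rho\sqrt J .
\]
\end{lemma}
\begin{proof}
Replace $\eta_j$ by $\eta_j\Id_{\{\|\eta_j\|\leq n^\ve\rho\}}$. This changes the sum by a vector of negligible expected norm. By John's theorem the norm is within a factor $d$ of a Euclidean one. Apply Azuma's inequality to each coordinate for that Euclidean norm.
\end{proof}

For probability measures on a countable set let $h(\mu,\nu)=\|\sqrt\mu-\sqrt\nu\|_2$ be the Hellinger distance. Recall that $\|\mu-\nu\|_1\leq2h$, that $h^2$ is jointly convex and is bounded by the relative entropy, and that $h$ does not increase when a Markov kernel is applied to both measures.

Finally, we use the martingale invariance principle \cite[Theorem VIII.3.33]{JS} in the following form. Suppose that, for an array of martingales, the predictable covariance at time $t$ tends to $t\Sigma$ in probability for each $t\in[0,1]$, and the sum of the fourth moments of the increments tends to $0$. Then the martingales converge weakly to the Brownian motion with covariance $\Sigma$.

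\section{Steering the walk}
\label{sec:steer}
Given $\ell,q\in\bN$ and $y\in\bZ^d$, let $\cA_{s,x}$ be the event that some path from $(s,x)$ to $(s+\ell,x+y)$ follows the first arrows except for at most $q$ steps, and that these {\em forced} steps belong to $\Lambda_0$.

\begin{proposition}\label{pr-steer}
Fix $I\in\bN$. For each large integer $k$ there are $\ell\in[k^{2I},k^{2I+4}]$ and $y\in\bZ^d$ such that, with $q=k^{I+4}$, the probability $\bP(\cA_{0,0}^c)$ decays faster than any power of $k$.
\end{proposition}

The idea is that the walk can have large fluctuations only if a small change of its starting point has a large effect at some earlier scale. That sensitivity can then be used to cancel the fluctuations.

\begin{proof}
We use the conventions of Section \ref{sec:prelim} with $n=k$. Let
\[
B=\{x\in\bZ^d:|x|\leq Rg\},\qquad m_0=1,\qquad m_{j+1}=k^2(g+m_j).
\]
Thus $k^{2j}\leq m_j\leq Cgk^{2j}$ for $j\leq I$. Let $\xi_j(x)$ be the position at time $m_j$ of the path which follows the arrows from $(0,x)$.

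A {\em rule of level $j$} is a $B$-valued function $\sigma$ of $(\xi_j(x))_{x\in B}$ and of the spare variable at $(0,0)$. Let $W_j$ be the set of all the vectors $\bE\xi_j(\sigma)$. It is bounded, it is convex thanks to the spare variable, and it contains $\bE\xi_j(0)+B$. For each linear functional $\lambda$,
\begin{equation}\label{eq:support}
\sup_{W_j}\lambda=\bE\max_{x\in B}\lambda(\xi_j(x)).
\end{equation}
Applying John's theorem to $\overline W_j$ and halving the ellipsoid, we find $c_j$ and $\cE_j$ such that
\[
c_j+\cE_j\subset W_j\subset c_j+2d\,\cE_j .
\]
Since $B-B\subset4d\,\cE_j$, each $\cE_j$ contains a ball whose radius depends only on $d$. Define $\cK_0=\cE_0$ and $\cK_{j+1}=k\cK_j+k^2\cE_j$, so that
\begin{equation}\label{eq:bodies}
\cK_i\subset 2\sum_{j<i}k^{i-j+1}\cE_j\qquad(i\geq1).
\end{equation}
Let $\|\cdot\|_j$ be the norm with unit ball $\cK_j$. We claim that
\begin{equation}\label{eq:fluct}
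\max_{x\in B}\|\xi_j(x)-c_j\|_j\prec1\qquad(0\leq j\leq I).
\end{equation}

For $j=0$ both vectors are $\cO(g)$. Assume \eqref{eq:fluct} for $j$, and split $\xi_{j+1}(0)$ into $k^2$ increments, each over $g+m_j$ steps. The increment $\eta$ which starts at time $s$ equals $\xi_j(x)\circ\tau_{s+g,X_s}$ for some random $x\in B$. A union bound over $X_s$ gives $\|\eta-c_j\|_j\prec1$. Choose linear coordinates in which $\cE_j$ is the Euclidean unit ball, and let $\pm\lambda$ be one of them. By Lemma \ref{lm-dec} and \eqref{eq:support}, w.o.p.
\[
\bE(\lambda(\eta)|\cF_s)\leq\bE\max_{x\in B}\lambda(\xi_j(x))+1\leq\lambda(c_j)+2d+1 .
\]
Hence $\bE(\eta|\cF_s)\in c_j+C\cE_j$ w.o.p. By Lemma \ref{lm-azuma}, for each $\ve>0$ we have w.o.p.
\[
\xi_{j+1}(0)-k^2c_j\in k^{1+\ve}\cK_j+Ck^2\cE_j\subset k^\ve\cK_{j+1}.
\]
By stationarity, $\max_{x\in B}\|\xi_{j+1}(x)-k^2c_j\|_{j+1}\prec1$. Taking the expectation along a rule with mean $c_{j+1}$ gives $\|c_{j+1}-k^2c_j\|_{j+1}\prec1$. This proves \eqref{eq:fluct}.

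We now build the path. Let $G$ be the smallest multiple of $|\Lambda_0|$ with $G\geq C_0Rg$. A {\em move of level $j$ with rule $\sigma$}, started at $(s,x)$, is defined as follows. Evaluate $\sigma$ on the field shifted by $\tau=\tau_{s+G,x+G\bar z}$. Go to $x+G\bar z+\sigma\circ\tau$ in $G$ forced steps, which is possible by \eqref{eq:reach}. Then follow the arrows for $m_j$ steps. The displacement is $G\bar z+\xi_j(\sigma)\circ\tau$, and it is determined by the field before the end of the move.

The path consists of stages $j=I,I-1,\dots,0$, in this order. Stage $j$ is made of $N_j=k^{I-j+3}$ moves of level $j$, all with the same rule. Its mean $w_j\in W_j$ will be a function of the endpoints of the earlier stages, so only polynomially many rules are involved. Write the displacement during stage $j$ as
\[
N_j(G\bar z+w_j)+e_j .
\]
Since $G\geq g$, Lemmas \ref{lm-dec} and \ref{lm-azuma} and \eqref{eq:fluct} give $\|e_j\|_j\prec\sqrt{N_j}$. For $j<i\leq I$ we have
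\[
k^{1/4}\sqrt{N_i}\;k^{i-j+1}=k^{5/4-(I-i+3)/2}N_j\leq k^{-1/4}N_j .
\]
Therefore, by \eqref{eq:bodies}, for each $i\geq1$ we can w.o.p.\ write
\[
e_i=\sum_{j<i}e_{ij},\qquad e_{ij}\in I^{-1}N_j\,\cE_j .
\]
At the end of stage $i$ we fix such a decomposition, setting $e_{ij}=0$ if there is none. We take
\[
w_j=c_j-N_j^{-1}\sum_{i>j}e_{ij}\in c_j+\cE_j\subset W_j .
\]

With this choice $e_1,\dots,e_I$ cancel, and w.o.p.\ the total displacement is $\sum_jN_j(G\bar z+c_j)+e_0$. The sum is deterministic, and $|e_0|\prec\sqrt{N_0}$ because $\cE_0$ has diameter $\cO(g)$. By \eqref{eq:reach}, a further deterministic number $\cO(N_0)$ of forced steps brings the path w.o.p.\ to a deterministic point $y$. The number of forced steps is $\cO(gk^{I+3})$. The duration $\ell$ is deterministic, is at least $m_I$, and is $\cO(gk^{2I+3})$.
\end{proof}

Ellipticity converts forced steps into probability.

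\begin{lemma}\label{lm-cost}
If $F\geq0$ is a function of $\omega$ which does not depend on the times in $[s,s+\ell)$, then
\[
\bE(F\,\Id_{\cA_{s,x}})\leq(2\ell/\kappa)^q\,\bE\big(F\,P_{s,s+\ell}(x,x+y)\big).
\]
\end{lemma}
\begin{proof}
A union bound gives
\[
P^\omega(\cA_{s,x})\leq\sum_\pi\sum_J\prod_{i\notin J}\omega_{s+i,\pi_i}(\pi_{i+1}-\pi_i).
\]
Here $\pi$ runs over the paths of length $\ell$ from $x$ to $x+y$, and $J$ runs over the sets of at most $q$ indices at which the step of $\pi$ lies in $\Lambda_0$. For each $\pi$ there are at most $(2\ell)^q$ such sets. Multiply by $F$ and take the expectation. By (E), applied to one site at a time, inserting the missing factors with $i\in J$ leaves at least a fraction $\kappa^q$ of each term.
\end{proof}

\section{Loss of memory of the starting point}
\label{sec:merge}
Let $\mathbf e_1,\dots,\mathbf e_d$ be the standard basis, and set
\[
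D_{s,t}(x,x')=h\big(P_{s,t}(x,\cdot),P_{s,t}(x',\cdot)\big),\qquad
u_n=\max_i\bE\,D_{0,n}(0,\mathbf e_i)^2 .
\]
Note that $D_{s,t}$ is non-increasing in $t$. Joining $x$ to $x'$ by a lattice path and using the Cauchy--Schwarz inequality, we get for $r\geq1$
\begin{equation}\label{eq:osc}
\bE\max_{|x|,|x'|\leq r}D_{0,n}(x,x')^2\leq Cr^{d+1}u_n .
\end{equation}

\begin{proposition}\label{pr-merge}
For each $\ve>0$ we have $u_n=\cO(n^{-1+\ve})$.
\end{proposition}
\begin{proof}
The vectors $w=z_2+z'-z_1-z$, with $z,z'\in\Lambda_0$, generate $\bZ^d$. By the triangle inequality and stationarity,
\begin{equation}\label{eq:gener}
u_n\leq C\max_w\bE\,D_{0,n}(0,w)^2 .
\end{equation}
Fix $z,z'$ and let
\[
U_{t,x}=D_{t+2,t+2+n}(x+z_1+z,\;x+z_2+z')^2 .
\]
This is a stationary field with mean $\bE D_{0,n}(0,w)^2$, and $U_{t,x}$ depends only on $\omega$ at times $\geq t+2$.

We first bound $U$ along the walk. Let $H_t$ be the $P^\omega$-expectation of the Shannon entropy of $P_{t,n}(X_t,\cdot)$. By concavity of the entropy $H_t$ is non-increasing, and $0\leq H_t\leq C\log n$. The entropy of a mixture exceeds the mean entropy of its components by their mean relative entropy with respect to the mixture. Hence, for $t\leq n-2$,
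\[
\begin{split}
H_t-H_{t+2}&\geq E^\omega\sum_{x}P_{t,t+2}(X_t,x)\,h\big(P_{t+2,n}(x,\cdot),P_{t,n}(X_t,\cdot)\big)^2\\
&\geq\frac14E^\omega\sum_{x,x'}P_{t,t+2}(X_t,x)P_{t,t+2}(X_t,x')D_{t+2,n}(x,x')^2 .
\end{split}
\]
Keeping one pair of two-step paths, we see that $4(H_t-H_{t+2})$ is at least
\[
\sum_xP_{0,t}(0,x)\,\omega_{t,x}(z_1)\omega_{t,x}(z_2)\,\omega_{t+1,x+z_1}(z)\,\omega_{t+1,x+z_2}(z')\,U_{t,x}.
\]
Applying (E) at the three distinct sites involved gives $4\,\bE(H_t-H_{t+2})\geq\kappa^3\,\bE U_{t,X_t}$. Summing over $t$, we find a time $t\in[n/2,n-2]$ such that
\begin{equation}\label{eq:entropy}
\bE\,U_{t,X_t}\leq C\,\frac{\log n}{n}.
\end{equation}

Next we remove the dependence on the walk. Since $\beta<2$ we can fix $I$ with $\beta(I+4)<2I$. Apply Proposition \ref{pr-steer} with $k=\lceil g^{1/(2I)}\rceil$. Then $g\leq\ell\leq Cg^2$ and $q=\cO((\log n)^c)$ for some $c<1$, so $(2\ell/\kappa)^q=n^{o(1)}$. Moreover $\bP(\cA_{0,0}^c)$ decays faster than any power of $g$. Put
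\[
s=t-\ell,\qquad V=U_{t,X_s+y},\qquad \cA=\cA_{s,X_s}.
\]
By Lemma \ref{lm-dec}, $\bE V$ equals $\bE D_{0,n}(0,w)^2$ up to a negligible error. By Lemma \ref{lm-cost} and \eqref{eq:entropy},
\begin{equation}\label{eq:good}
\begin{split}
\bE(V\Id_\cA)&=\sum_x\bE\big(P_{0,s}(0,x)\,\Id_{\cA_{s,x}}U_{t,x+y}\big)\\
&\leq n^{o(1)}\sum_x\bE\big(P_{0,s}(0,x)P_{s,t}(x,x+y)U_{t,x+y}\big)\\
&\leq n^{o(1)}\,\bE U_{t,X_t}\leq n^{-1+o(1)} .
\end{split}
\end{equation}

It remains to treat $\cA^c$. Decomposing the two laws in the definition of $V$ according to their first $g$ steps, and using the joint convexity of $h^2$, we get
\[
V\leq O\circ\tau_{t+2+g,\,X_s+y},\qquad\text{where } O=\max_{|x|,|x'|\leq R(g+2)}D_{0,n-g}(x,x')^2 .
\]
Both $\cA$ and $X_s$ are $\cF_t$ measurable. By Lemma \ref{lm-dec} and \eqref{eq:osc}, up to a negligible error,
\begin{equation}\label{eq:bad}
\bE(V\Id_{\cA^c})\leq\bP(\cA^c)\,\bE O\leq Cg^{d+1}\,\bP(\cA^c)\,u_{n-g}.
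\end{equation}
Also $\Id_{\cA^c}\leq\sum_{|x|\leq Rg}\Id(\cA^c_{s,X_{s-g}+x})$. So Lemma \ref{lm-dec} gives $\bP(\cA^c)\leq Cg^d\,\bP(\cA_{0,0}^c)$, again up to a negligible error. Thus the coefficient of $u_{n-g}$ in \eqref{eq:bad} tends to $0$.

Combining \eqref{eq:gener}, \eqref{eq:good} and \eqref{eq:bad}, we obtain for large $n$
\[
u_n\leq n^{-1+\ve}+\tfrac12u_{n-g}.
\]
Since $(n-g)/n\to1$, the proposition follows by induction on $n$.
\end{proof}

\section{Proof of Theorem \ref{th-main}}
\label{sec:proof}
Let $X'$ be the path from $(0,z)$ which follows the second arrows, and let $Z_t=X'_t-X_t$. Given $\omega$, the walks $X$ and $X'$ are independent. We take $z=0$, except in the proof of (c), where we allow $|z|\leq n^{(\alpha+2)/\alpha'}$. Let $\nu_{m,z}$ be the annealed law of $(X_m,X'_m-z)$, defined for all $z$. Both its marginals equal the annealed law of $X_m$.

We cut time into blocks. Given $m\in[n^{1/3},n]$, set $s_j=j(g+m)$ and $K=\lfloor n/(g+m)\rfloor$. By \eqref{eq:osc} and Proposition \ref{pr-merge},
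\begin{equation}\label{eq:Delta}
\Delta=\max_{|x|\leq Rg}\|P_{0,m}(x,\cdot)-P_{0,m}(0,\cdot)\|_1\quad\text{satisfies}\quad\bE\Delta^2\prec m^{-1}.
\end{equation}

\begin{lemma}\label{lm-block}
Let $0\leq s\leq n$, $\xi=X_{s+g+m}-X_s$ and $\xi'=X'_{s+g+m}-X'_s$. The $\ell^1$ distance between $\nu_{m,Z_s}$ and the law of $(\xi,\xi')$ given $\cF_s$ is $\cO_\prec(m^{-1/2})$.

Suppose that $|X_m-c|\prec\rho$, with $c$ and $\rho\geq1$ deterministic. Then $|\xi-c|,|\xi'-c|\prec\rho$, and the moments of order $i=1,2$ of these two laws about $(c,c)$ differ by $\cO_\prec(\rho^im^{-1/2})$.
\end{lemma}
\begin{proof}
Given $\omega$ and $\cF_s$, the vectors $\xi$ and $\xi'$ are independent. The law of $X_s+\xi$ is a mixture of the measures $P_{s+g,s+g+m}(x,\cdot)$ with $|x-X_s|\leq Rg$. Hence
\begin{equation}\label{eq:quenchedblock}
\big\|\operatorname{Law}(\xi\,|\,\omega,\cF_s)-P_{0,m}(0,\cdot)\circ\tau_{s+g,X_s}\big\|_1\leq\Delta\circ\tau_{s+g,X_s},
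\end{equation}
and likewise for $\xi'$. Take the conditional expectation given $\cF_s$, and apply Lemma \ref{lm-dec} to the shifts of $\Delta$ and to the products of two transition probabilities. This proves the first statement.

The bounds on $\xi$ and $\xi'$ follow from stationarity and a union bound over the positions at time $s+g$. To compare the moments, truncate both laws at distance $n^\ve\rho$ from $(c,c)$.
\end{proof}

\begin{lemma}\label{lm-tail}
There is $\bv\in\bR^d$ such that $|\bE X_n-n\bv|\prec1$ and $|X_n-n\bv|\prec\sqrt n$.
\end{lemma}
\begin{proof}
Let $a_n=\bE X_n$. Suppose that $|X_n-a_n|\prec n^\chi$ for some $\chi\in[1/2,1]$, which is true for $\chi=1$. Take $m=\lfloor\sqrt n\rfloor$. By Lemma \ref{lm-block} each block increment is $a_m+\cO_\prec(m^\chi)$, and its conditional mean is $a_m+\cO_\prec(m^{\chi-1/2})$. Lemma \ref{lm-azuma} gives
\[
|X_n-Ka_m|\prec\sqrt K\,m^\chi+Km^{\chi-1/2}+m\prec n^{\chi/2+1/4}.
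\]
The same bound holds for $a_n-Ka_m$, so $\chi$ can be replaced by $\chi/2+1/4$. Iterating, $|X_n-a_n|\prec\sqrt n$.

Now Lemma \ref{lm-block} with $n=m$ gives $|a_{s+m}-a_s-a_m|\leq C_\ve m^\ve$ for $s\leq m$. Therefore $2^{-j}a_{2^jm}$ converges as $j\to\infty$, the limit is within $\cO(m^\ve)$ of $a_m$, and it is additive in $m$. So it has the form $m\bv$.
\end{proof}

The law of large numbers follows by the Borel--Cantelli lemma. Write
\[
\bar X_t=X_t-t\bv,\quad \bar X'_t=X'_t-z-t\bv,\quad
\Sigma_m=\frac{\bE(\bar X_m\otimes\bar X_m)}m,\quad c_m(z)=\bE(\bar X_m\cdot\bar X'_m).
\]
By Lemma \ref{lm-tail} and a union bound, $|\bar X_t-\bar X_s|\prec\sqrt{t-s}$ for $0\leq s<t\leq n$. Let $\eta_j=\bar X_{s_{j+1}}-\bar X_{s_j}$, define $\eta_j'$ similarly, and let $\bE_j=\bE(\cdot|\cF_{s_j})$. Lemma \ref{lm-block} gives
\begin{equation}\label{eq:moments}
\begin{gathered}
|\eta_j|\prec\sqrt m,\qquad|\bE_j\eta_j|\prec1,\qquad|\bE_j(\eta_j\otimes\eta_j)-m\Sigma_m|\prec\sqrt m,\\
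|\bE_j(\eta_j\cdot\eta'_j)-c_m(Z_{s_j})|\prec\sqrt m .
\end{gathered}
\end{equation}

\begin{proof}[Proof of (a)]
Let $n^{3/4}/2\leq m\leq n^{3/4}$, and consider the martingale $M_J=\sum_{j<J}(\eta_j-\bE_j\eta_j)$. By \eqref{eq:moments},
\begin{equation}\label{eq:mart}
\max_{t\leq n}\big|\bar X_t-M_{\lfloor t/(g+m)\rfloor}\big|\prec K+\sqrt m\prec n^{3/8}.
\end{equation}
The increments of $M$ have conditional covariance $m\Sigma_m+\cO_\prec(\sqrt m)$, and $|\Sigma_m|\prec1$. Comparing the second moments of $\bar X_n$ and $M_K$ gives $|\Sigma_n-\Sigma_m|\prec n^{-1/8}$.

The value $m=\lfloor n^{3/4}\rfloor$ is admissible for every $n'\in[n,2n]$, so $|\Sigma_{n'}-\Sigma_n|\prec n^{-1/8}$ in this range. Hence $\Sigma_n$ converges to some $\Sigma$, and
\begin{equation}\label{eq:rate}
|\Sigma_n-\Sigma|\prec n^{-1/8}.
\end{equation}
The fourth moments of the increments of $M/\sqrt n$ add up to $\cO_\prec(Km^2/n^2)$, which tends to $0$. The martingale invariance principle and \eqref{eq:mart} complete the proof.
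\end{proof}

\begin{proof}[Proof of (b)]
Fix a unit vector $\mathbf u$ and let $Q_n(\mathbf u)=\bE\Var^\omega(\mathbf u\cdot X_n)$, where $\Var^\omega$ is the quenched variance. We show that, for each $\ve>0$ and large $n$,
\begin{equation}\label{eq:qvar}
Q_n(\mathbf u)\geq n^{1-\ve}.
\end{equation}
Since $\mathbf u\cdot\Sigma_n\mathbf u\geq Q_n(\mathbf u)/n$, this and \eqref{eq:rate} give $\mathbf u\cdot\Sigma\mathbf u>0$.

Choose $i$ with $\mathbf u\cdot\mathbf e_i\neq0$. Let $\mu,\mu'$ be the quenched laws of $\mathbf u\cdot X_n$ for the walks started at $0$ and at $\mathbf e_i$. Call their means $A,A'$ and their variances $V,V'$, and let $D=D_{0,n}(0,\mathbf e_i)$. For every real $c$, the Cauchy--Schwarz inequality gives
\[
|A-A'|\leq D\left(2\int(r-c)^2\,d(\mu+\mu')(r)\right)^{1/2}.
\]
With $c=n\,\mathbf u\cdot\bv$ we get $|A-A'|\leq D\cdot\cO_\prec(\sqrt n)$. With $c=A$ we get
\[
|A-A'|\leq D\sqrt{2(V+V')}+\sqrt2\,D\,|A-A'| .
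\]
By stationarity $\bE(A'-A)=\mathbf u\cdot\mathbf e_i$ and $\bE V=\bE V'=Q_n(\mathbf u)$. Hence
\[
|\mathbf u\cdot\mathbf e_i|\leq2\sqrt{u_nQ_n(\mathbf u)}+\cO_\prec(n^{-1/2}),
\]
and \eqref{eq:qvar} follows from Proposition \ref{pr-merge}.
\end{proof}

For (c) we control the quenched mean $b_n=E^\omega\bar X_n$ by means of the two walks, in the spirit of \cite{BS, RAS, DKL}.

\begin{lemma}\label{lm-mean}
Under {\rm(S)} there is $\delta\in(0,1)$ such that $\bE|b_n|^2=\cO(n^{1-\delta})$.
\end{lemma}
\begin{proof}
We have $c_n(z)=\bE(b_n\cdot b_n\circ\tau_{0,z})$, so we must bound $c_n(0)$. Take $m=\lfloor n^{3/4}\rfloor$. Using \eqref{eq:mart} for both walks, and \eqref{eq:moments}, we get
\begin{equation}\label{eq:recursion}
c_n(z)=\sum_{j<K}\bE\,c_m(Z_{s_j})+\cO_\prec(n^{7/8}).
\end{equation}

We first treat distant starting points. Let $\rho(n,r)=\sup_{|z|\geq r}|c_n(z)|/n$. By (S) and the bound $|\bE b_n|\prec1$,
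\begin{equation}\label{eq:far}
\rho(n,r)\leq Cn^{\alpha+1}r^{-\alpha'}+Cn^{-1/2}.
\end{equation}
If $|z|\geq r\geq n^{3/5}$, then w.o.p.\ $|Z_{s_j}|\geq r/2$ for all $j\leq K$. Using \eqref{eq:recursion} for $|z|\leq n^{(\alpha+2)/\alpha'}$ and \eqref{eq:far} for larger $z$, we obtain
\[
\rho(n,r)\leq\rho(m,r/2)+Cn^{-1/9}\qquad(r\geq n^{3/5}).
\]
Starting from $r=n^{3/5}$, iterate this a fixed number $i$ of times, with $(\alpha+1)(3/4)^i<\alpha'/2$, and then apply \eqref{eq:far}. The result is that, for some $\delta_0>0$,
\begin{equation}\label{eq:far2}
\rho(n,n^{3/5})=\cO(n^{-\delta_0}).
\end{equation}

Now let $z=0$ and $r=m^{3/5}$. We show that the two walks are rarely within distance $r$. Let $y_j$ be the first coordinate of $Z_{s_j}$ and let $\zeta_j=y_{j+1}-y_j$. Under each $\nu_{m,z'}$ the two displacements are independent given $\omega$. So Lemma \ref{lm-block} and \eqref{eq:qvar} give, w.o.p.,
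\[
\bE_j\zeta_j^2\geq2Q_m(\mathbf e_1)-\cO_\prec(\sqrt m)\geq m^{1-\ve}.
\]
Also $|\bE_j\zeta_j|\prec1$, and $|\zeta_j|\leq r$ w.o.p. The function $\phi(y)=\sqrt{r^2+y^2}$ is convex, with $|\phi'|\leq1$, and $\phi''\geq1/(12r)$ on $[-2r,2r]$. Taylor's formula therefore gives, for large $n$,
\[
\bE\big(\phi(y_{j+1})-\phi(y_j)\big)\geq\frac{m^{1-\ve}}{24r}\,\bP(|y_j|\leq r)-m^\ve .
\]
Sum over $j<K$. Since $\phi(y_K)-\phi(0)\leq|y_K|\prec\sqrt n$ and $K\leq\sqrt n$,
\[
\sum_{j<K}\bP(|Z_{s_j}|\leq r)\prec\frac{r\sqrt n}{m}.
\]
As $\sup_{z'}|c_m(z')|\prec m$, \eqref{eq:recursion} and \eqref{eq:far2} yield
\[
c_n(0)\prec nm^{-\delta_0}+r\sqrt n+n^{7/8}.
\]
This is enough, since $r\sqrt n\leq n^{19/20}$.
\end{proof}

\begin{proof}[Proof of (c)]
Take $m=\lfloor n^{1-\delta/4}\rfloor$, so that $K$ is of order $n^{\delta/4}$. Let $d_j$ and $V_j$ be the conditional expectations of $\eta_j$ and of $\eta_j\otimes\eta_j$ given $\omega$ and $\cF_{s_j}$. Let $B_m=E^\omega(\bar X_m\otimes\bar X_m)$, and write $\tau_j=\tau_{s_j+g,X_{s_j}}$. By \eqref{eq:quenchedblock} and Lemma \ref{lm-tail},
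\[
\begin{split}
|d_j-b_m\circ\tau_j|&\prec1+\sqrt m\,\Delta\circ\tau_j,\\
|V_j-B_m\circ\tau_j|&\prec\sqrt m+m\,\Delta\circ\tau_j .
\end{split}
\]
Lemmas \ref{lm-dec} and \ref{lm-mean} and \eqref{eq:Delta} then give
\[
\bE|d_j|^2\prec m^{1-\delta},\qquad\bE|V_j-B_m\circ\tau_j|\prec\sqrt m .
\]
The matrix $B_m\circ\tau_j$ is $\cF_{s_{j+1}}$ measurable and is $\cO_\prec(m)$. By Lemma \ref{lm-dec}, its conditional mean given $\cF_{s_j}$ is $m\Sigma_m$ up to a negligible error. By Lemma \ref{lm-azuma} and \eqref{eq:rate},
\[
\bE\max_{J\leq K}\Big|\sum_{j<J}(V_j-d_j\otimes d_j)-s_J\Sigma\Big|\prec\sqrt K\,m+Km^{7/8}+Km^{1-\delta}.
\]
Moreover $\bE\sum_j|d_j|\prec Km^{(1-\delta)/2}\prec n^{1/2-\delta/4}$. Consequently the random variable
\[
\begin{split}
Y_n={}&\frac1{\sqrt n}\sum_{j<K}|d_j|+\frac1{\sqrt n}\max_{t\leq n}\big|\bar X_t-\bar X_{s_{\lfloor t/(g+m)\rfloor}}\big|+\frac1{n^2}\sum_{j<K}|\eta_j|^4\\
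&+\frac1n\max_{J\leq K}\Big|\sum_{j<J}(V_j-d_j\otimes d_j)-s_J\Sigma\Big|
\end{split}
\]
satisfies $\bE Y_n=\cO(n^{-\delta'})$ for some $\delta'>0$.

Let $n_i=i^N$, with $N$ an integer larger than $1/\delta'$. Then $\sum_i\bE Y_{n_i}<\infty$, so $E^\omega Y_{n_i}\to0$ for almost every $\omega$. For such $\omega$, the $P^\omega$-martingales $n^{-1/2}\sum_{j<J}(\eta_j-d_j)$ satisfy the hypotheses of the martingale invariance principle along $(n_i)$, and their uniform distance from \eqref{eq:rescaled} tends to $0$ in probability. This proves (c) along $(n_i)$.

For $n_i\leq n\leq n_{i+1}$, the process \eqref{eq:rescaled} is obtained from the one with index $n_{i+1}$ by rescaling time and space by factors which tend to $1$. The limit has continuous paths, so the whole sequence converges.
\end{proof}

\section{Proof of Theorem \ref{th-counter}}
\label{sec:counter}
We confine the walk to vertical strips by a hierarchy of rare pulses, each level correcting the errors left by the previous one, as in fault tolerant automata \cite{Ga}. The same pulses push the walk up in even strips and down in odd strips. All the strips are shaken by a common noise, which makes the environment mixing. The notation of this section is independent of the previous ones.

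Choose an integer $B\geq10$ so large that, with $M=128B$,
\[
\frac{\log B}{3\log M}\geq\theta,\qquad\frac2B<\delta .
\]
For $k\geq1$ let $r_k=M^k$, $p_k=\exp(-B^k)$ and $T_k=\lceil p_k^{-2}\rceil$. The environment is built from the following independent ingredients.
\begin{itemize}
\item I.i.d.\ variables $\zeta_t$, $t\in\bZ$, uniform on $\{-1,0,1\}$.
\item A Haar distributed $M$-adic integer $V_0$. We set $V_{t+1}=V_t-\zeta_t$.
\item For each $k\geq1$, a random set of {\em $k$-marks}, containing each time independently with probability $p_k$.
\end{itemize}
Level $k$ is {\em on} at time $t$ if there is a $k$-mark in $(t-r_k,t]$. Since $\sum r_kp_k<\infty$, there is a highest level $\lambda_t$ which is on. We put $\lambda_t=0$ if there is none.

For an $M$-adic integer $W$ and $k\geq1$, write $W\equiv ir_k+u \pmod{2r_k}$, with $i\in\{0,1\}$ and $-r_k/2\leq u<r_k/2$. Set
\[
F_k(W)=(-\operatorname{sign}u,\;(-1)^i),\qquad F_0=0 .
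\]
From the site $x=(x^1,x^2)$ at time $t$, the walk makes with probability $1-\kappa$ the {\em regular} step
\[
(\zeta_t,0)+F_{\lambda_t}(x^1+V_t).
\]
With probability $\kappa$ it makes an {\em error}, that is, a uniform step in $\Lambda=\{-2,\dots,2\}^2$. Here $\kappa>0$ is a small constant depending on $B$. The error times and error steps are sampled in advance, independently of everything else. This environment is uniformly elliptic and invariant under space-time shifts. The {\em $k$-system} is the model obtained by ignoring the levels above $k$.

\begin{lemma}
The environment satisfies {\rm(T$_\theta$)}.
\end{lemma}
\begin{proof}
Let $f,f',L,s,t$ be as in (T$_\theta$). We may assume that $t$ is large. Choose $k$ with $r_k^3\leq t<r_{k+1}^3$. The probability that a level above $k$ is on at some time of the cube is at most
\[
CL\sum_{j>k}r_jp_j\leq CLe^{-B^{k+1}/2}\leq CLe^{-t^\theta/2}.
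\]
So it suffices to consider the $k$-system. There $f$ is determined by $V_s$ and by the $\zeta$'s and marks up to time $s$. The function $f'$ is determined by $V_{s+t}$ modulo $2r_k$, by the $\zeta$'s from time $s+t$ on, and by the marks after time $s+t-r_k>s$. Given all the other variables just listed, $V_{s+t}$ modulo $2r_k$ is the position of a lazy random walk on $\bZ/2r_k\bZ$ after $t-1$ steps. Its law is within $Cr_ke^{-ct/r_k^2}\leq Ce^{-c't^{1/3}}$ of the uniform one in total variation.
\end{proof}

Let $W_t=X^1_t+V_t$. In a $k$-system only $V_0$ modulo $2r_k$ matters, so we can regard $W_t$ as an integer. A regular step moves it one unit towards $r_{\lambda_t}\bZ$, and leaves it in place if it is already there or if $\lambda_t=0$. An error moves it by at most $3$.

\begin{lemma}\label{lm-trap}
If $\kappa$ is small enough, the following hold for every $k\geq1$, conditionally on any value of $W_0$ and of the marks before time $0$.
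\begin{itemize}
\item[(A$_k$)] In the $(k-1)$-system, $\max_{t\leq T_k}|W_t-W_0|<r_k/8$, except with probability $p_{k+1}^{10}$.
\item[(B$_k$)] In the $k$-system, except with probability $p_{k+1}^7$, two things happen. First, $\max_{t\leq T_{k+1}}|W_t-W_0|<7r_k$. Second, at all but $2r_k$ of the times $t<T_{k+1}$ at which level $k$ is on, $W_t$ is within $r_k/4$ of one and the same multiple of $r_k$.
\end{itemize}
\end{lemma}
\begin{proof}
In the $0$-system $W$ moves only at errors, so (A$_1$) holds if $\kappa T_1\leq p_2^{10}$.

Assume (A$_k$). For each $s<T_{k+1}$ consider the following three events.
\begin{itemize}
\item There is no $k$-mark in $[s,s+T_k)$.
\item There are more than $r_k/100$ errors in $[s,s+r_k)$.
\item The $(k-1)$-system, started from $W_s$ at time $s$ and driven by the same randomness, moves by at least $r_k/8$ within time $T_k$.
\end{itemize}
Each has probability at most $p_{k+1}^{10}=\exp(-10B^{k+1})$. For the first, use the bound $\exp(-1/p_k)$. For the second, use the bound $2^{r_k}\kappa^{r_k/100}$, which is at most $e^{-10Br_k}$ for small $\kappa$. For the third, use (A$_k$). So, except with probability $3T_{k+1}p_{k+1}^{10}\leq p_{k+1}^7$, none of these events occurs for any $s$. Suppose that this is the case.

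Then $W$ moves by less than $r_k/8$ during any interval in which level $k$ is off. Let $\rho_t$ be the distance from $W_t$ to $r_k\bZ$. While level $k$ is on,
\[
\rho_{t+1}\leq\big(\rho_t-1+4\cdot\Id_{\{\text{error at time }t\}}\big)_+ .
\]
An interval of length $u$ contains at most $(u+r_k)/100$ errors. So if level $k$ is on throughout $[s,s+u)$, then
\[
\rho_{s+u}\leq(\rho_s-0.96\,u)_++r_k/25 .
\]
In particular $\rho\leq r_k/25$ whenever level $k$ has been on for the last $r_k$ steps. Let $t_*$ be the first time at which this happens, counting only steps made after time $0$. Every maximal interval in which level $k$ is on has length at least $r_k$. Hence, from $t_*$ until $T_{k+1}$,
\[
\rho_t\leq r_k/25+r_k/8+r_k/25<r_k/4,
\]
and $W$ stays near one multiple of $r_k$. Before $t_*$, level $k$ is on for at most $2r_k$ steps and is off during at most one interval. The total displacement is therefore at most $6r_k+r_k/8+r_k/2<7r_k$. This proves (B$_k$).

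Finally, to move by $r_{k+1}/8=16Br_k$ within time $T_{k+1}$, the $k$-system must make $2B$ successive displacements of size between $7r_k$ and $8r_k$, each within time $T_{k+1}$. By (B$_k$) and the strong Markov property, this has probability at most $p_{k+1}^{14B}\leq p_{k+2}^{10}$. This proves (A$_{k+1}$).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-counter}]
Let $n=\lfloor p_{k+1}^{-1/2}\rfloor\leq T_{k+1}$, so that $np_k\sim n^{1-2/B}$ as $k\to\infty$. Let $\tilde X$ be the walk obtained by replacing $V_0$ with $V_0+r_k$ and keeping all the other randomness. It has the same annealed law as $X$.

Since $\sum_{j>k}(n+r_j)p_j\to0$, with probability tending to $1$ both walks follow the $k$-system up to time $n$. Adding $r_k$ to $W$ does not change $F_j(W)$ for $j<k$. It preserves the first component of $F_k(W)$ and reverses the second. Thus $X^1_t=\tilde X^1_t$ for $t\leq n$, and $X^2_n-\tilde X^2_n$ is a sum of terms $\pm2$, one for each regular step made while level $k$ is on.

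With probability tending to $1$ there are at least $np_k/2$ such steps and, by (B$_k$), all but $2r_k$ of the terms have the same sign. Since $r_k=o(np_k)$,
\[
\bP\big(|X_n-\tilde X_n|\geq np_k/2\big)\longrightarrow1\qquad(k\to\infty).
\]
If $(X_n-a_n)/n^{1-\delta}$ were tight, then so would be $(X_n-\tilde X_n)/n^{1-\delta}$ along this sequence. That is impossible, because $2/B<\delta$.
\end{proof}

\end{document}
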